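# Perfect t-embeddings exist exactly for braces and cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chelkak, Laslier and Russkikh asked whether every sufficiently non-degenerate weighted planar bipartite graph has a perfect t-embedding. We prove that one exists if and only if the graph is a brace or a cycle, whatever the weights and the outer face. For a brace with outer degree 2k and generic weights, there are finitely many inequivalent perfect t-embeddings, and at least k−1. We obtain the discrete Gauss map as a critical point of an indefinite functional and then integrate a closed one-form.

## 1. The problem and the results

Throughout, G is a finite, simple, 2-connected plane bipartite graph with a perfect matching, colour classes B and W, and edge weights χ>0. Its outer cycle is $b_1,w_1,\dots,b_k,w_k$, counterclockwise, with k≥2.

The *augmented dual* G\* has one inner vertex for each bounded face of G. The edges dual to $b_jw_j$ and $w_jb_{j+1}$ end at boundary vertices $p_j$ and $q_j$, which are joined in a cycle $p_1q_1\dots p_kq_k$. The bounded faces of G\*, called *tiles*, correspond to the vertices of G.

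A *perfect t-embedding* [CLR] is an orientation-preserving straight-line embedding T of G\* in ℂ, with convex tiles, such that:

1. the edge dual to bw has length $g(b)\chi_{bw}g(w)$, for some positive function g;
2. at each inner vertex, the angles of the black tiles sum to π;
3. each boundary side lies on a line tangent to the unit circle, with the circle on its inner side, and the inner edge at each boundary vertex bisects the angle there and points towards 0.

Without condition 3, T is a *t-embedding*. Perfect t-embeddings lift to discrete surfaces in $\mathbb R^{2,2}$. They are the input to the theorem of [CLR] relating dimer height fluctuations to the Gaussian free field on a maximal surface. That paper leaves their existence open and predicts it for all sufficiently non-degenerate graphs.

### Previous results

- Existence was known for non-degenerate graphs of outer degree four [KLRR, CLR]. See [G2, Example 2.5] on the non-degeneracy needed.
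- Explicit constructions cover Aztec diamonds, tower graphs and the uniformly weighted hexagon [CR, BNR, KV].
- Galashin [G1] proved that non-degenerate graphs have t-embeddings, without condition 3. Basok, Laslier and Russkikh [BLR] gave another construction of t-embeddings.
- Galashin also proved existence and uniqueness for a different, "T-dual" boundary condition. He notes that this does not settle the perfect case [G1, Theorem 9.17, Remark 9.19]. For the perfect case he gives negative results, including a weighted graph with four inequivalent perfect t-embeddings [G1, Example 9.22].

To my knowledge, no general existence theorem was known for any outer degree above four.

### New results

G is a *brace* if every nonempty X⊂B satisfies

$$|N(X)|\ge\min(|X|+2,\ |W|),$$

where N(X) is the set of neighbours of X. The condition is symmetric in the colours. By Hall's theorem, a brace still has a perfect matching after deleting any one, or any two, vertices of each colour. Braces are the indecomposable pieces in the tight cut decomposition of bipartite matching covered graphs [L].

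**Theorem A.** The following are equivalent:

1. G has a perfect t-embedding for some positive weights.
2. G has a perfect t-embedding for all positive weights.
3. G is a brace or a cycle.

Equivalence of embeddings is defined in §2. Embeddings related by a Lorentz transformation are equivalent.

**Theorem B.** Let G be a brace with outer degree 2k, and fix any positive weights off the outer cycle. For almost every choice of weights on the outer cycle, the number of equivalence classes of perfect t-embeddings is finite, at least k−1, and congruent to k−1 modulo 2. If k=2, there is exactly one class for all weights.

Thus uniqueness fails generically for every brace of outer degree at least six.

### Method

Bobenko, Hoffmann and Smeenk [BHS] construct discrete constant mean curvature surfaces from combinatorial data. They first find the Gauss map as a critical point of a functional, and then recover the surface by integrating a closed one-form on edges. We follow them in using a variational principle, with a different functional. Like their spherical functional, ours cannot simply be minimized. We obtain critical points by computing the total index of its gradient modulo 2k.

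The description of boundary data by 2-planes follows [G1]. The principle that boundary conditions force embeddedness appears in [KLRR, CLR, G1]. We prove the version we need by a sign count in the style of [GGT]. The maximum principle in §6 is that of T-graphs [KS].

## 2. Conventions

Write $[z,z']=\operatorname{Im}(\bar zz')$. The letters f and g will denote real-linear maps defined on ℂ.

Choose a real Kasteleyn matrix $K(b,w)=\pm\chi_{bw}$. By Kasteleyn's lemma, the product of its signs along a cycle of length 2d enclosing m vertices is $(-1)^{d+m+1}$. Since G has a perfect matching, K is invertible.

Values at outer vertices are extended *antiperiodically*: they change sign when the index increases by k. The same applies to each index of a matrix. The sign product on the outer cycle is $(-1)^{k+1}$, so after sign changes at vertices we may assume

$$K(b_j,w_j)>0>K(b_{j+1},w_j)\qquad(j\in\mathbb Z).\tag{1}$$

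These conventions survive the colour exchange $b'_j=w_j$, $w'_j=b_{j+1}$, $K'=-K^{\mathsf T}$.

Orient the dual edge $(bw)^*$ with b on its right. Conditions 1 and 2 imply [KLRR] that there is a nowhere vanishing function $F:B\cup W\to\mathbb C$ with

$$dT((bw)^*)=F(b)K(b,w)F(w).\tag{2}$$

It is unique up to multiplying $F|_B$ by a constant and $F|_W$ by its inverse.

The lifted surface in $\mathbb R^{2,2}\cong\mathbb R^2\otimes\mathbb R^2$ has increments $K(b,w)\,F(b)\otimes F(w)$. So F records the planes of its faces and serves as its Gauss map. Two perfect t-embeddings are *equivalent* if their functions F differ by invertible real-linear maps applied separately on B and on W.

An antiperiodic complex sequence x is *positive* if $[x_l,x_{l'}]>0$ whenever $l<l'<l+k$. It is *nonnegative* if the weak inequalities hold and its terms span the plane.

A nonnegative sequence without zero terms has arguments $\alpha_j$ with $0\le\alpha_{j+1}-\alpha_j<\pi$ and $\alpha_{j+k}=\alpha_j+\pi$. It is positive exactly when every $[x_j,x_{j+1}]$ is positive.

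We identify x with the function on B that equals $x_j$ at $b_j$ and vanishes elsewhere. Finally, put

$$M_{jl}=K^{-1}(w_j,b_l).$$

## 3. Convex tiles from positive boundary data

In this section G is a brace.

**Lemma 1.** Every $M_{jl}$ is nonzero. If w≠w′ lie on a common face and b≠b′ lie on the outer face, the corresponding 2×2 minor of $K^{-1}$ is nonzero.

*Proof.* By Jacobi's identity, each quantity is, up to a nonzero factor, a signed sum over perfect matchings of G with the indicated vertices deleted. Such matchings exist. Two of them differ along cycles. Each cycle encloses an even number of remaining vertices, and either no deleted vertex or exactly w and w′. By Kasteleyn's lemma, all terms have the same sign. ∎

For a real or complex sequence x, put $F=K^{-1}x$ on W and $y=Mx$, so that $y_j=F(w_j)$.

The *list* at a black vertex b consists of the numbers $K(b,w)F(w)$ in counterclockwise cyclic order. If $b=b_j$, we insert $-x_j$ at the position of the outer face. Every list sums to zero.

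A *corner* is a pair of consecutive entries of a list. *Inner* corners correspond to incidences of black vertices with bounded faces. By (1), the 2k *outer* corners are, up to positive factors,

$$(-x_j,\ y_j)\quad\text{and}\quad(-y_j,\ -x_{j+1}).\tag{3}$$

For real x, a corner is a *change* if its entries have opposite signs.

**Lemma 2.** Let x be real, without zeros, with exactly one sign change per k steps. Suppose $K^{-1}x$ has no zeros. Then:

(a) every list has exactly two changes;

(b) every bounded face has exactly one corner that is not a change;

(c) if $x_jx_{j+1}<0$, then $x_jy_j>0$.

*Proof.* Every list has at least two changes, so there are at least 2|B| in total.

A bounded face of degree 2d has d corners. Its number of changes has the parity of d+1, so at least one corner is not a change. There are |E|−k inner corners and |E|−2|B|+1 bounded faces. Hence at most 2|B|−k−1 inner corners are changes.

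Exactly one of the corners (3) is a change if $x_jx_{j+1}>0$. Otherwise both are changes if $x_jy_j>0$, and neither is if $x_jy_j<0$. So at most k+1 outer corners are changes.

The upper and lower bounds agree, and every inequality is an equality. ∎

Apply (c) to generic x with $x_l>0$ for $j-k<l\le j$. By Lemma 1, $K^{-1}x$ has no zeros for generic x. We obtain $M_{jl}\ge0$, and Lemma 1 makes this strict:

$$M_{jl}>0\qquad(0\le j-l<k).\tag{4}$$

**Lemma 3.** Let x be positive. Then every list is the sequence of side vectors of a strictly convex counterclockwise polygon. At each bounded face of G, the interior angles of these polygons sum to π.

*Proof.* By (4), $[y_j,x_j]>0$ and $[y_j,x_{j+1}]>0$. So outer corners turn strictly left.

We next show that the entries of an inner corner are linearly independent. Otherwise, for some nonzero functional f, the function $u=f\circ F$ vanishes at both white vertices w, w′ of that corner. Call such a corner *null*.

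Every real sequence without zeros that is close to $f\circ x$ has exactly one sign change. By Lemma 1, we can therefore perturb $f\circ x$ so that Lemma 2 applies, nonzero values keep their signs, and the signs at w and w′ are arbitrary.

If the list for u containing the null corner has a nonzero entry, it has entries of both signs. A suitable perturbation then produces four changes, contradicting (a). So this entire list vanishes.

Suppose the face containing the null corner has a white vertex w″ with u(w″)≠0. Along an arc of the face, the parity of the number of non-changes flips when the sign at one endpoint flips. We can make this number odd on both the arc from w″ to w and the arc from w′ to w″. This contradicts (b). So all corners of the face are null.

The incidence graph of black vertices and bounded faces is connected. Hence all lists for u vanish, and $f\circ x=0$, which is impossible.

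Each corner thus has an unsigned turning angle κ∈(0,π). For a uniformly random unit functional f, it becomes a change with probability κ/π. Averaging (a) and (b) gives

$$\sum\kappa=2\pi\ \text{ at each black vertex},\qquad \sum(\pi-\kappa)=\pi\ \text{ at each bounded face}.$$

A closed polygon of total absolute curvature 2π is convex. So all turns in one list have the same sign.

Now go around a bounded face. At each corner w, b, w′, take the signed angle from $K(b,w)F(w)$ to $-K(b,w')F(w')$. By the Kasteleyn condition, these angles sum to π modulo 2π. Their absolute values π−κ sum to π, so they too have a common sign. By connectivity, all turns have the sign of the outer ones. ∎

**Lemma 4.** We have

$$M_{jl}M_{j'l'}<M_{jl'}M_{j'l}\qquad(l<l'\le j<j'<l+k).\tag{5}$$

*Proof.* It suffices to treat j′=j+1, since the other cases follow by multiplication.

For positive x, the list at $b_{j+1}$ has consecutive entries $-cy_j,\ -x_{j+1},\ c'y_{j+1}$, with fixed c,c′>0. Convexity gives $[-y_j,\,-x_{j+1}+c'y_{j+1}]\ge0$.

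Let x tend to a sequence supported on l and l′ modulo k, with $[x_l,x_{l'}]=1$. Then $x_{j+1}\to0$, and in the limit

$$0\ge[y_j,y_{j+1}]=M_{jl}M_{j+1,l'}-M_{jl'}M_{j+1,l}.$$

Lemma 1 excludes equality. ∎

## 4. The variational principle

Call any real antiperiodic matrix M *admissible* if it satisfies (4) and (5). We always write y=Mx.

Sequences x that span the plane, taken modulo $GL_2^+(\mathbb R)$, form the Grassmannian of oriented 2-planes in $\mathbb R^k$. In it, consider the open set R and the compact set Q⊃R given by

$$R=\{x\text{ and }y\text{ positive}\},\qquad Q=\{x\text{ nonnegative},\ [y_{j-1},y_j]\ge0\text{ for all }j\}.$$

**Lemma 5.** On Q, we have $[y_j,x_j]>0$ and $[y_j,x_{j+1}]>0$, and y is nonnegative. The arguments $\alpha_j$ of $x_j$ and $\beta_j$ of $y_j$ can be chosen nondecreasing, with

$$\alpha_{j+1}-\pi<\beta_j<\alpha_j.\tag{6}$$

*Proof.* If $x_j=0$, then (5) gives

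$$[y_{j-1},y_j]=\sum_{j-k<l<l'<j}(M_{j-1,l}M_{jl'}-M_{j-1,l'}M_{jl})[x_l,x_{l'}]<0.$$

So no $x_j$ vanishes on Q. Now (4) gives the two strict inequalities, and hence a choice of $\beta_j$ satisfying (6).

By (6), $\beta_{j+k}=\beta_j+\pi$ and $|\beta_j-\beta_{j-1}|<\pi$. The condition $[y_{j-1},y_j]\ge0$ then gives $\beta_j\ge\beta_{j-1}$. ∎

Our functional is

$$\boxed{\ \Phi(x)=\sum_{j=1}^k\log\frac{[y_j,x_j]}{[y_j,x_{j+1}]},\qquad y=Mx.\ }$$

It is $GL_2^+$-invariant and smooth near Q. Define

$$\tilde x_j=\frac{y_j}{[y_j,x_j]}-\frac{y_{j-1}}{[y_{j-1},x_j]}=\frac{[y_{j-1},y_j]}{[y_{j-1},x_j][y_j,x_j]}\,x_j,\tag{7}$$

$$\tilde y_j=\frac{x_j}{[y_j,x_j]}-\frac{x_{j+1}}{[y_j,x_{j+1}]}=\frac{[x_j,x_{j+1}]}{[y_j,x_j][y_j,x_{j+1}]}\,y_j.\tag{8}$$

Then $d\Phi=\sum_j[\tilde x_j,\delta x_j]-\sum_j[\tilde y_j,\delta y_j]$. So x is critical exactly when

$$\tilde x=M^{\mathsf T}\tilde y.\tag{9}$$

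**Lemma 6.** Every critical point in Q lies in R.

*Proof.* Any line through 0 has a direction in some interval $[\alpha_j,\alpha_{j+1}]$ of positive length. For this j, $\tilde y_j$ is nonzero, and by (6) it is not on that line. So $\tilde y$ spans the plane, and by (8) it is nonnegative.

By (9) and (4), each $\tilde x_l$ is a positive combination of k consecutive terms of $\tilde y$. Its bracket with the first nonzero one of these terms is nonzero. Thus $\tilde x_l\ne0$, and (7) gives $[y_{l-1},y_l]>0$.

If $\tilde y_l=0$, then (9) and (5) give

$$[\tilde x_l,\tilde x_{l+1}]=\sum_{l<j<j'<l+k}(M_{jl}M_{j',l+1}-M_{j,l+1}M_{j'l})[\tilde y_j,\tilde y_{j'}]<0,$$

contradicting (7). Hence $[x_l,x_{l+1}]>0$ by (8). ∎

**Proposition 7.** If G is a brace, every critical point of Φ in R gives a perfect t-embedding.

*Proof.* We first construct the boundary. Set

$$T(p_j)=\frac{x_jy_j}{[y_j,x_j]},\qquad T(q_j)=\frac{x_{j+1}y_j}{[y_j,x_{j+1}]}.\tag{10}$$

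These points have arguments $\alpha_j+\beta_j$ and $\alpha_{j+1}+\beta_j$. The arguments increase in steps from (0,π), by 2π in total. So the points form a simple counterclockwise polygon. Its sides are

$$T(p_j)-T(q_{j-1})=x_j\tilde x_j,\qquad T(q_j)-T(p_j)=-y_j\tilde y_j.\tag{11}$$

By (10), they lie on the lines $e^{2i\alpha_j}(\mathbb R-i)$ and $-e^{2i\beta_j}(\mathbb R-i)$. These lines are tangent to the unit circle, which lies to their left. At each vertex, reflection in the line through 0 exchanges the two rays along the adjacent sides. So the ray towards 0 bisects the angle.

Now put $F=K^{-1}x$ on W and $F=(K^{\mathsf T})^{-1}\tilde y$ on B. Then $F(w_j)=y_j$, and (9) gives $F(b_j)=\tilde x_j$. The one-form (2), extended to the boundary by (11), is therefore closed around every tile. Integrate it to extend T to G\*.

The counterclockwise sides of a black tile b are its list multiplied by −F(b). By Lemma 3, black tiles are strictly convex and positively oriented, and their angles sum to π at each inner vertex. Since $\tilde y$ is positive, colour exchange gives the same for white tiles.

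Extend T homeomorphically over each tile. The angle sums are 2π, so T is a local homeomorphism in the interior. A point off the edges is covered as many times as the boundary winds around it: once inside the polygon and never outside. Hence T is an embedding.

Condition 1 follows from (2). By (1), (2) and (10), the inner edges at boundary vertices point towards 0. ∎

## 5. The index of the gradient

A vector field on an open manifold with compact zero set has a total index: the signed number of zeros after a small generic perturbation. The index is constant along deformations whose total zero set is compact.

**Proposition 8.** Let M be admissible and k≥3. The total index of ∇Φ on R is congruent to ±(k−1) modulo 2k. In particular, Φ has a critical point in R.

*Proof.* Put h=π/k and n=(k−1)/2.

**Step 1: reduction to one matrix.** The inequalities (5) are linear in the logarithms of the entries (4). So admissible matrices form a path-connected set. Along a path, the critical points in Q form a compact set, and by Lemma 6 they stay in R. Hence the index does not depend on M.

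We may therefore take the discrete Hilbert transform

$$M_{jl}=\frac1{k\sin((j-l+\frac12)h)}.$$

It is admissible because −log sin is strictly convex on (0,π).

**Step 2: Fourier description.** Let $\psi_d=(d+\frac12)h$ and

$$S_r=\frac1k\sum_{d=0}^{k-1}\frac{e^{-i(2r+1)\psi_d}}{\sin\psi_d}.$$

Then $S_0=-i$, and $S_r-S_{r-1}=-\frac{2i}k\sum_de^{-2ir\psi_d}=0$ for $1\le r\le k-1$. So for $0\le r<k$, the matrix M sends the sequence $e^{i(2r+1)lh}$ to $-ie^{i(2r+1)(j+1/2)h}$.

Thus M is orthogonal, and the pairs (x,Mx) are exactly those of the form

$$x_j=(-1)^j\lambda_{2j},\quad y_j=(-1)^j\lambda_{2j+1},\quad \lambda_a=\lambda(ah),\quad \lambda(s)=\sum_{r=0}^{k-1}c_re^{i(r-n)s}.\tag{12}$$

Put $D_a=[\lambda_{a+1},\lambda_a]$, $V(s)=[\lambda(s+h),\lambda(s-h)]$ and $V_a=V(ah)$. Sums over a run modulo 2k.

On Q we have $D_a>0$ and $V_a\ge0$. The set R is the part of Q where all $V_a>0$. Moreover,

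$$\Phi=\sum_a(-1)^a\log D_a.$$

The shift $\tau\lambda(s)=\lambda(s+h)$ generates an isometric action of ℤ/2k on the Grassmannian. It preserves Q and R, and Φ∘τ=−Φ.

Let λ∈Q. By (6), the vectors $\lambda_a$ turn clockwise in steps from (0,π), by (k−1)π over 2k steps. For generic f, the function f∘λ therefore changes sign across exactly k−1 of the 2k intervals $(ah,(a+1)h)$. It is a binary form of degree k−1 in $(\cos\frac s2,\sin\frac s2)$, so these intervals contain all its roots. No interval has a sign change for every generic f. Hence the forms Re λ and Im λ are coprime.

**Step 3: stresses.** Normalize representatives so that Re x and Im x are orthonormal. For $t\in\mathbb R^{2k}$ put

$$\omega_t(\delta\lambda)=\sum_a(-1)^at_a[\lambda_a,\delta\lambda_a].$$

The tangent space of the Grassmannian consists of the variations whose real and imaginary parts are orthogonal to the plane of x. Let $Z_t(\lambda)$ be the tangent vector dual to the restriction of $\omega_t$.

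Call t a *stress* at λ if $\omega_t(g\lambda)=0$ for all real-linear g:ℂ→ℂ. Equivalently,

$$\sum_a(-1)^at_a|\lambda_a|^2=0,\qquad\sum_a(-1)^at_a\lambda_a^2=0.\tag{13}$$

We claim:

(∗) *A stress t at λ∈Q satisfies $Z_t(\lambda)=0$ if and only if t is constant.*

For a stress, $Z_t=0$ means that $\omega_t$ vanishes on all variations. Since M is orthogonal, this means that $t_a\lambda_a=\lambda^\sharp(ah)$ for some $\lambda^\sharp$ of the form (12). This holds for every constant t.

Conversely, if it holds, then $[\lambda(s),\lambda^\sharp(s)]$ is a trigonometric polynomial of degree at most k−1 with 2k zeros. So it vanishes identically. Coprimality makes $\lambda^\sharp$ a constant real multiple of λ, proving (∗).

By (7) and (8), $\nabla\Phi=Z_{t^0}$, where $t^0_a=V_a/(D_{a-1}D_a)$. This is a stress because Φ is invariant. We also use

$$t^1_a=\frac{V_a}{E_a},\qquad E_a=\sum_{a'\equiv a\ (\mathrm{mod}\ 2)}V_{a'}|\lambda_{a'}|^2>0.$$

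Write $t^\sigma=(1-\sigma)t^0+\sigma t^1$ and $Z^\sigma=Z_{t^\sigma}$ for 0≤σ≤1. Each of these fields satisfies

$$Z(\tau\lambda)=-\tau Z(\lambda).\tag{14}$$

**Step 4: points with symmetry.** Let Σ⊂Q be the compact set of points with nontrivial stabilizer. We claim that $t^1$ is a stress on Σ.

The first equation in (13) holds by definition. Suppose $\tau^d$ fixes the point λ, where 0<d<2k. Then $\lambda_{a+d}=e^{i\gamma}\lambda_a$ for some γ. The turning angles are d-periodic with mean −nh, so we may take γ=−ndh. The sequence $t^1$ is also d-periodic. Shifting the index by d multiplies the second sum in (13) by

$$(-1)^de^{-2indh}=e^{idh}\ne1.$$

So that sum vanishes, as claimed.

At a point of Σ∖R, some $V_a$ is zero. Then $t^\sigma$ is a nonzero stress with a zero entry, and (∗) gives $Z^\sigma\neq0$.

Consequently, the points of Q∖R where some $Z^\sigma$ vanishes form a compact invariant set disjoint from Σ. Choose an invariant smooth function σ(λ)∈[0,1] that is 0 on this set and 1 near Σ. Put $Z(\lambda)=Z^{\sigma(\lambda)}(\lambda)$. By Lemma 6, the linear homotopy from ∇Φ to Z has no zeros on Q∖R. So the two fields have the same index, and Z satisfies (14).

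We now show that the only zero of Z on Σ is $\lambda^0(s)=e^{-ins}$. At such a zero, $t^1$ is constant by (∗). Then V(s+2h)−V(s) has 2k zeros and degree at most k−1, so it vanishes. A trigonometric polynomial of degree below k with period 2π/k is constant. Thus V is constant.

Choose a basis $P_1,P_2$ of the complex span of Re λ and Im λ with distinct top frequencies m>m′. Up to a nonzero factor,

$$V(s)=P_1(s+h)P_2(s-h)-P_2(s+h)P_1(s-h).$$

Its coefficient at frequency m+m′ is a nonzero multiple of sin((m−m′)h), which is nonzero. Hence m′=−m.

The span is closed under conjugation, so it contains no frequency below −m. It is therefore spanned by $e^{\pm ims}$. The k−1 sign changes found in Step 2 force m=n, and $D_a>0$ fixes the orientation. So the point is $\lambda^0$. Conversely, $\lambda^0$ lies in R and is a zero.

**Step 5: linearization at $\lambda^0$.** Use the chart

$$(c_1,\dots,c_{k-2})\longmapsto e^{-ins}+\sum_{r=1}^{k-2}c_re^{i(r-n)s}.$$

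The shift τ multiplies $c_r$ by $e^{irh}$. Let $U_r$ be the $c_r$-plane, and let $U=U_2\oplus\dots\oplus U_{k-2}$, which is zero if k=3.

Let L be the derivative of Z at 0. By (14), Lτ=−τL. Comparing eigenvalues gives $LU_1=0$ and $LU_r\subset U_{k-r}$ for $2\le r\le k-2$.

We show that L is invertible on U. To first order, the normalization of Step 3 only multiplies the chart representative by a fixed constant. The derivative of $E_a$ is zero, because $E_a$ is τ²-invariant and τ² fixes no nonzero tangent vector. So $\delta t^1_a$ is a fixed nonzero multiple of

$$\delta V_a=2\operatorname{Re}\sum_r c_r\sin((r+1)h)\,e^{irah}.$$

Constant t gives $Z_t=0$ everywhere, so $Lc=Z_{\delta t^1}(\lambda^0)$.

For nonzero c∈U, the sequence $\delta t^1$ is nonzero and contains none of the frequencies 0, ±1, k modulo 2k. At $\lambda^0$, equations (13) say precisely that the frequencies k and ±1 are absent. So $\delta t^1$ is a nonconstant stress, and Lc≠0 by (∗).

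**Step 6: the count.** Write points of the chart as $(c_1,\xi)\in U_1\oplus U$. The field

$$Z^\flat(c_1,\xi)=(\bar c_1^{\,k-1},\ L\xi)$$

satisfies (14), since $e^{-i(k-1)h}=-e^{ih}$. It has an isolated zero at the origin, of index ±(k−1).

Using an invariant cutoff supported in a small ball, replace Z by $Z^\flat$ near the origin. This does not change the total index. Points of Σ in the ball have $c_1=0$, and there both fields equal $L\xi+O(|\xi|^2)$. So no new zero appears on Σ.

The remaining zeros form a compact subset of R∖Σ, where ℤ/2k acts freely. On R∖Σ, fields satisfying (14) are sections of a vector bundle over the quotient. We can therefore make these zeros nondegenerate while preserving (14).

They then come in orbits of size 2k. The dimension 2k−4 is even, so the minus sign in (14) does not affect local indices. Each orbit contributes ±2k, and the proposition follows. ∎

### Proof of Theorem A, (3)⇒(2)

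Let G be a brace. Its matrix M is admissible by (4) and Lemma 4. If k≥3, apply Propositions 8 and 7.

If k=2, positive sequences form a single open $GL_2^+$-orbit, so Φ is constant on them. By (4), det M>0, so y is positive whenever x is. Thus R is a single critical point, and Proposition 7 applies.

Now let G be a cycle. Take $x_j=e^{ij\pi/k}$ and $y_j=e^{-i\theta}x_j$, with 0<θ<π−π/k. Join the vertices of the polygon (10) to 0. Conditions 2 and 3 hold. The only gauge invariant of the weights is their alternating product, and

$$\prod_j\frac{|T(p_j)|}{|T(q_j)|}=\left(\frac{\sin(\theta+\pi/k)}{\sin\theta}\right)^k$$

takes every positive value. So condition 1 holds for a suitable θ. ∎

## 6. Necessity

In this section G need not be a brace. Let T be a perfect t-embedding, with F as in (2). All tiles are strictly convex, because at each inner vertex at least two positive angles of each colour sum to π.

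The inner edges at boundary vertices point towards 0. So (1) gives

$$T(p_j)=\mu_jF(b_j)F(w_j),\qquad T(q_j)=\nu_jF(b_{j+1})F(w_j),\qquad\mu_j,\nu_j>0.\tag{15}$$

The arguments of $F(b_{j+1})/F(b_j)$ and $F(w_{j+1})/F(w_j)$ are therefore the angles subtended at 0 by the boundary sides. These lie in (0,π) and total 2π. By antiperiodicity, each of the two families totals an odd multiple of π, hence exactly π. So the sequences $F(b_j)$ and $F(w_j)$ are positive.

Define a matrix A, supported on the outer edges, by $A(b_j,w_j)=\mu_j$ and $A(b_{j+1},w_j)=-\nu_j$. Put $\hat K=K-A$. Then $F(b)\hat K(b,w)F(w)$ is the increment of T after all boundary vertices have been moved to 0. Summing around tiles gives

$$\hat K\,F|_W=0,\qquad \hat K^{\mathsf T}F|_B=0.$$

**Proposition 9.** If G is not a cycle, the real kernels of $\hat K$ and $\hat K^{\mathsf T}$ consist only of the functions $f\circ F|_W$ and $f\circ F|_B$, respectively.

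*Proof.* By colour exchange, it suffices to treat $\hat K^{\mathsf T}$.

*A maximum principle.* Let $v\in\ker\hat K^{\mathsf T}$ and $u=f\circ F|_W$. Integrate the closed form $v(b)\hat K(b,w)u(w)$ on the ordinary dual graph, starting from 0 at the outer face. Call the values at inner vertices $H_v$, and set

$$H_v(p_j)=\mu_jv(b_j)u(w_j),\qquad H_v(q_j)=\nu_jv(b_{j+1})u(w_j).$$

Then $H_v$ has increment $v(b)K(b,w)u(w)$ along every edge $(bw)^*$ of G\*.

At an inner vertex of degree 2d, the edges point alternately in and out. At a strict local maximum, the product of their increments would have sign $(-1)^d$. The Kasteleyn condition gives $(-1)^{d+1}$. So **no inner vertex is a strict local maximum**.

Adding small generic functionals of F to v and u makes all increments nonzero. Passing to the limit shows that $H_v$ attains its maximum on the boundary.

*Choice of u and v.* Take $u(w)=[F(w_0),F(w)]$. Then $u(w_j)>0$ for 0<j<k, and $u(w_k)=0$.

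Suppose $v\in\ker\hat K^{\mathsf T}$ is not a functional of F. Then it is not one even on $b_1,\dots,b_k$. Indeed, a kernel vector vanishing there is killed by $A^{\mathsf T}$, hence by the invertible matrix $K^{\mathsf T}$.

The vectors $(F(b_l),v(b_l))\in\mathbb R^3$, for 1≤l≤k, thus generate a three-dimensional cone. It is pointed, since the $F(b_l)$ lie in an open half-plane. It has at least three extreme rays, so one of them has an index j with 1<j<k. Apply a linear functional exposing this ray. This replaces v by another kernel vector satisfying

$$v(b_j)=0,\qquad v(b_l)<0\quad(1\le l\le k,\ l\ne j).$$

Write $H=H_v$. Let Θ be the complex function obtained in the same way from $F|_B$ in place of v.

The maximum principle applies to every real linear combination of H, Re Θ and Im Θ. So each value of (Θ,H) is a convex combination of boundary values, and hence a nonnegative combination of the vectors $(F(b_l),v(b_l))$. Therefore

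$$H\le0,\qquad H(z)=0\ \Longrightarrow\ \Theta(z)\in\mathbb RF(b_j).\tag{16}$$

Also, H vanishes at all vertices of the tile $b_j$.

*Every white tile touching the tile $b_j$ has u≠0.* Among outer white tiles, only $w_k$ has u=0. By convexity, each outer tile lies in the triangle spanned by its boundary side and 0. Since 1<j<k, the tiles $b_j$ and $w_k$ can meet only at 0.

If they do, the tile $b_j$ is its whole triangle. Then the next outer tile contains 0, and so on around the boundary. The outer tiles fill the polygon and G is a cycle, which is excluded.

Suppose instead that a non-outer white tile w touches $b_j$ and has u(w)=0. Then H=0 on w, and $u=c[F(w),F(\cdot)]$ for some real c≠0.

For each neighbour b of w, let $(bw')^*$ be the edge following $(bw)^*$ clockwise around b. Strict convexity gives

$$K(b,w)K(b,w')[F(w),F(w')]<0.$$

By (16), the increment $v(b)K(b,w')u(w')$ is nonpositive. Hence $c\,v(b)K(b,w)\ge0$. These numbers sum to zero over b, so v(b)=0 for every neighbour b of w.

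Thus H vanishes at both ends of $(bw')^*$, while Θ changes along it by a nonzero real multiple of F(b). By (16), F(b) is parallel to $F(b_j)$. By (2), all sides of the tile w are then parallel, which is absurd.

*The contradiction.* Choose a functional g with $g(F(b_j))>0$. Let z be a vertex of the tile $b_j$ minimizing g∘Θ. Since $u(w_{j-1})$ and $u(w_j)$ are positive, (1) shows that g∘Θ decreases along the inner edges leaving $q_{j-1}$ and $p_j$. So z is an inner vertex.

At the two neighbours of z on the tile $b_j$, we have H=0 and a strictly larger value of g∘Θ.

Every other edge at z borders a black tile $b\ne b_j$. Going around z, the line ℝF(b) rotates by the successive white angles, which total π. So F(b) is not parallel to $F(b_j)$. By (16), H<0 at the other end of this edge.

For small ε>0, z is therefore a strict local maximum of $H-\varepsilon\,g\circ\Theta=H_{v-\varepsilon g\circ F}$. This is impossible. ∎

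### Proof of Theorem A, (1)⇒(3)

Suppose G is neither a cycle nor a brace. Choose a nonempty X⊂B with N(X)≠W and |N(X)|≤|X|+1.

Since tiles are nondegenerate, Re F and Im F are linearly independent on N(X). Both are killed by the submatrix of $\hat K$ with rows X and columns N(X). Its rank is thus at most |X|−1. Hence there is a nonzero $v\in\ker\hat K^{\mathsf T}$ supported on X.

By Proposition 9, v=f∘F. Take w∉N(X). Then v vanishes at all neighbours of w, and the values of F at those neighbours span the plane. So f=0, a contradiction.

The implication (2)⇒(1) is trivial, so Theorem A is proved. ∎

## 7. Proof of Theorem B

Let G be a brace.

**Equivalence classes correspond to critical points.** Let T be a perfect t-embedding. Multiply $F|_B$ and $F|_W$ by opposite phases so that the side $q_0p_1$ has direction $F(b_1)^2$.

Reflect successively in the bisectors, whose directions are given by (15). This shows that the side $p_jq_j$ has direction $-F(w_j)^2$, and the side $q_{j-1}p_j$ has direction $F(b_j)^2$. Tangency to the unit circle now gives

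$$\mu_j=\frac1{[F(w_j),F(b_j)]},\qquad\nu_j=\frac1{[F(w_j),F(b_{j+1})]}.\tag{17}$$

Put $y_j=F(w_j)$ and $x=KF|_W=Ay$, so that y=Mx. By (17) and the identity in (7), $x_j$ is a positive multiple of $F(b_j)$. Hence x∈R.

Formulas (7) and (8) then give $\tilde x_j=F(b_j)$ and $\tilde y=A^{\mathsf T}F|_B=K^{\mathsf T}F|_B$. So (9) holds, and T is the embedding of Proposition 7.

Replacing x by gx, with $g\in GL_2^+(\mathbb R)$, applies g to $F|_W$ and g/det g to $F|_B$. Conversely, equivalent embeddings have sequences x related by an invertible linear map, and positivity forces its determinant to be positive. So equivalence classes correspond bijectively to critical points of Φ in R.

For k=2, R is one point, which proves the last assertion. From now on k≥3, so the brace G is not a cycle.

**Critical points are generically nondegenerate.** We show that dΦ, as a function of the point of R and the outer weights, is transverse to the zero section.

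For any x∈R, put $F|_W=K^{-1}x$ and $F|_B=(K^{\mathsf T})^{-1}\tilde y$. Differentiating $K^{-1}$ gives

$$\frac{\partial\Phi}{\partial K(b,w)}=[F(b),F(w)].$$

Suppose transversality fails at a critical point. Then some nonzero tangent vector δx lies in the kernel of the Hessian and satisfies $\delta[F(b),F(w)]=0$ on every outer edge.

The Hessian condition says $\delta(\tilde x-M^{\mathsf T}\tilde y)=0$, that is, $\delta F(b_j)=\delta\tilde x_j$. Hence $[y_j,\tilde x_j]$ and $[y_{j-1},\tilde x_j]$ have zero variation. By (7), the identity

$$x_j=\frac{y_j}{[y_j,\tilde x_j]}-\frac{y_{j-1}}{[y_{j-1},\tilde x_j]}$$

holds throughout R. Differentiating it and using (17) gives δx=Aδy. Equivalently, $\hat K\,\delta F|_W=0$.

By Proposition 9, $\delta F|_W=gF|_W$ for some real-linear g. Thus δx=gx, which is the zero tangent vector of the Grassmannian. This contradiction proves transversality.

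By parametric transversality, all critical points in R are nondegenerate for almost every choice of outer weights. By Lemma 6 they form a compact set, so there are finitely many. Each has index ±1, and by Proposition 8 the indices sum to ±(k−1) modulo 2k. Their number is therefore at least k−1 and has the parity of k−1. ∎
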